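\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\newtheorem*{algH}{Horizon Algorithm}
\numberwithin{equation}{section}

\def\rr{\mathbb R}
\def\zz{\mathbb Z}
\def\ve{\varepsilon}
\def\de{\delta}
\def\la{\lambda}
\def\Om{\Omega}
\def\De{\Delta}
\def\cF{\mathcal F}
\def\cK{\mathcal K}
\def\cE{\mathcal E}
\def\id{\mathrm{id}}
\def\Lip{\mathrm{Lip}}
\def\sm{\smallsetminus}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step~#1.}}

\title[PL homeomorphisms are Sobolev limits of diffeomorphisms]
{All PL homeomorphisms of a ball are Sobolev limits of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study two problems on homeomorphisms of $\rr^n$, one from geometric
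function theory and one from nonlinear elasticity. First, we show that every
compactly supported PL homeomorphism is a composition of bi-Lipschitz maps of
arbitrarily small distortion. Second, we use this to solve the problem of
approximating PL homeomorphisms by diffeomorphisms in the Sobolev norm: this is
possible on contractible domains in every dimension, and on all domains when
$n\le 7$. We then solve the \emph{Ball--Evans problem} for bi-Lipschitz
homeomorphisms of bounded contractible domains in all dimensions $n\ge5$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Call a map $g=\id+d$ of $\rr^n$ a \emph{move} if $d$ has compact support and
Lipschitz constant $\Lip(d)<1$. Call it an \emph{$\ve$-move} if in addition
$\Lip(d)\le\ve$. Every move is a bi-Lipschitz homeomorphism, and an $\ve$-move
changes distances by a factor between $1-\ve$ and $1+\ve$.

\begin{thm}[small factorization theorem]\label{t:factor}
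Let $f$ be a PL, or more generally piecewise smooth, homeomorphism of $\rr^n$
whose support is a compact subset of an open ball $B$. Then, for every $\ve>0$,
the map $f$ is a finite composition of $\ve$-moves supported in~$B$.
\end{thm}

\begin{cor}\label{c:sphere}
For every $\ve>0$, every orientation preserving PL homeomorphism of the round
sphere $S^n$ is a finite composition of $(1+\ve)$-bi-Lipschitz homeomorphisms.
\end{cor}

The \emph{factorization problem} asks whether the same holds for all
bi-Lipschitz homeomorphisms. The answer is known to be positive for
logarithmic spirals \cite{FH88}, for $C^1$ diffeomorphisms of the sphere
\cite{FM12}, and outside a set of small measure \cite{DRS24}. For
quasiconformal maps of manifolds, see \cite{McM26}. We do not solve the general
problem (cf.~\S\ref{ss:fin-general}), but the PL case is enough for our main
application.

Fix $1\le p,q<\infty$. For homeomorphisms $f,g:\Om\to\De$ between open subsets
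of $\rr^n$, put
\begin{align*}
\operatorname{dist}(f,g)\,:=\,{}&\sup|f-g|\,+\,\sup|f^{-1}-g^{-1}|\\
&+\,\|f-g\|_{W^{1,p}(\Om)}\,+\,\|f^{-1}-g^{-1}\|_{W^{1,q}(\De)}.
\end{align*}

\begin{thm}[smoothing theorem]\label{t:smooth}
Let $f:\Om\to\De$ be a PL homeomorphism between open subsets of $\rr^n$. Suppose
that $\Om$ is contractible, or that $n\le7$. Then for every $\ve>0$ there is a
$C^\infty$ diffeomorphism $g:\Om\to\De$ with $\operatorname{dist}(f,g)<\ve$.
\end{thm}

This was proved for $n=2$ by Mora-Corral and Pratelli \cite{MP14}, and for
$n=3,4$ by Campbell, D'Onofrio and V\'itek \cite{CDV25}. To our knowledge, it was
open in every dimension $n\ge5$, even for a ball. Munkres's theory \cite{Mun60}
produces diffeomorphisms, but does not control their derivatives. For $n\ge 7$
a singular point need not be removable by any local change, because of exotic
spheres. For $n\ge9$ some assumption on $\Om$ is necessary, see
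\S\ref{ss:fin-obstr}.

The question comes from the \emph{Ball--Evans problem}, which asks whether
Sobolev homeomorphisms can be approximated by PL homeomorphisms or by
diffeomorphisms, see \cite{Bal10} and the survey \cite{Hen25}. The answer is
positive in the plane \cite{IKO11,HP18}, and negative for $n\ge4$ and small~$p$
\cite{CHT18}. By Theorem~\ref{t:smooth}, on the domains above it suffices to
find PL approximations. We do so for bi-Lipschitz maps.

\begin{thm}[Ball--Evans problem for bi-Lipschitz maps]\label{t:BE}
Let $n\ge5$, let $\Om\subset\rr^n$ be a bounded contractible open set, and let
$f:\Om\to\De\subset\rr^n$ be a bi-Lipschitz homeomorphism. Then for every
$\ve>0$ there is a $C^\infty$ diffeomorphism $g:\Om\to\De$ with
$\operatorname{dist}(f,g)<\ve$.
\end{thm}

The planar counterpart is due to Daneri and Pratelli \cite{DP14}. We know of no
earlier proof in any dimension $n\ge5$.

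Part of our proof of Theorem~\ref{t:factor} resembles the argument by which Adiprasito and Pak
\cite{AP24} found common stellar subdivisions. They make a triangulation
compatible with the rays from an \emph{anchor}, solve the problem on the
\emph{horizon} by induction on dimension, lift each move from the horizon along
the rays, and remove what is left by radial moves. Section~\ref{s:general} has similar steps for
homeomorphisms, with $\ve$-moves in place of stellar subdivisions. Their theorem
itself is not used. The passage from germs to maps relies on infinite
repetition, an old device (see \cite{Mat71}) which Fletcher and Markovic
\cite{FM12} applied to the factorization of diffeomorphisms. The PL approximation
in Section~\ref{s:BE} has a different source: it adapts Carleson's finiteness
method, as used by Tukia and V\"ais\"al\"a \cite{TV82}.

\section{Basic definitions and notation}\label{s:def}

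A map on an open subset of $\rr^n$ is \emph{PL} if it is affine on each simplex
of a locally finite triangulation by straight simplices. A homeomorphism is
\emph{piecewise smooth} if it is locally bi-Lipschitz, and is $C^1$ on each
simplex of such a triangulation. The PL structure on $S^n$ is given by radial
projection from the boundary of a simplex. The \emph{support} of a
homeomorphism is the closure of the set of points which it does not fix.

For an open set $U$, denote by $\cF(U)$ the group generated by the moves
supported in~$U$, and let $\cF:=\cF(\rr^n)$. A homeomorphism between open sets
is \emph{factorable at}~$x$ if it agrees near $x$ with an element of~$\cF$. It
is \emph{locally factorable} if this holds at every point of its domain.
Compositions and inverses of locally factorable maps are locally factorable.

A map $d$ is \emph{homogeneous} if $d(sx)=s\,d(x)$ for all $s\ge0$. A
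\emph{conical move} is a map $\id+d$ with $d$ homogeneous and $\Lip(d)<1$.
Denote by $\cK$ the group generated by conical moves. It contains
$GL_n^+(\rr)$, which is connected. A \emph{cone map} is a homeomorphism of
$\rr^n$ that is linear on each of finitely many convex polyhedral cones covering
$\rr^n$.

Two elementary facts are used throughout. A continuous map on $\rr^n$ which is
locally $c$-Lipschitz on an open set, and is zero on its complement, is
$c$-Lipschitz. Also, for $0\le\varphi\le1$ we have
\begin{equation}\label{eq:cut}
\Lip(\varphi d)\,\le\,\Lip(d)\,+\,\Lip(\varphi)\sup_{\varphi\ne0}|d|.
\end{equation}

\section{One-dimensional case}\label{s:line}

On a line, a homeomorphism can be joined to the identity by linear
interpolation. The same works for maps which act along parallel lines or along
rays.

\begin{lemma}\label{l:line}
Let $d:\rr^n\to\rr^n$ be Lipschitz. Suppose that $g_t=\id+td$, $0\le t\le1$, are
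homeomorphisms whose inverses have a common Lipschitz constant. Then, for every
$\ve>0$, both $g_1$ and $g_1^{-1}$ are finite compositions of maps $\id+d'$ with
$\Lip(d')\le\ve$. Here $d'$ vanishes wherever $d$ does, and $d'$ is homogeneous
if $d$ is.
\end{lemma}

\begin{proof}
We have $g_s\,g_t^{-1}=\id+(s-t)\,d\circ g_t^{-1}$, and $g_t$ fixes the zeros
of~$d$. Divide $[0,1]$ into short intervals.
\end{proof}

The lemma has four immediate consequences.

\smallskip
\noindent(a) Every element of $\cF(U)$ is a composition of $\ve$-moves supported
in a compact subset of $U$ which does not depend on~$\ve$. Likewise, every
element of $\cK$ is a composition of conical moves with $\Lip(d)\le\ve$.

\smallskip
\noindent(b) Theorem~\ref{t:factor} holds for $n=1$. Indeed, here $f'\ge c$ for
some $0<c\le1$, and then $g_t'\ge c$ for all~$t$.

\smallskip
\noindent(c) The \emph{shear} $(y,t)\mapsto(y,\,t+M|y|_1)$ of
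$\rr^{n-1}\times\rr$ lies in~$\cK$.

\smallskip
\noindent(d) Let $\rho>0$ be constant on open rays from the origin and Lipschitz
on the unit sphere. Then the \emph{radial map} $x\mapsto\rho(x)\,x$ lies
in~$\cK$. Indeed, $g_t^{-1}(x)=x/(1-t+t\rho(x))$.

\begin{lemma}\label{l:coord}
If $\psi:U\to U'$ is a $C^1$ diffeomorphism, then
$\psi\,\cF(U)\,\psi^{-1}=\cF(U')$.
\end{lemma}

\begin{proof}
Let $g=\id+d$ be an $\ve$-move supported in a fixed compact set $K\subset U$.
Then $|d|\le\ve\operatorname{diam}K$. The derivative of $\psi g\psi^{-1}$ at
$\psi(x)$ is $D\psi(g(x))\,(I+Dd(x))\,D\psi(x)^{-1}$, which tends to $I$
uniformly as $\ve\to0$. So $\psi g\psi^{-1}$ is a move for small~$\ve$. Now
use~(a).
\end{proof}

\section{General algorithm, preparation}\label{s:prep}

In this section we reduce Theorem~\ref{t:factor} to a statement about cone maps.
Neither of the two reductions involves induction on dimension.

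\subsection{From cones to germs}
Let $f$ be an orientation preserving piecewise smooth homeomorphism defined
near~$x$. Its \emph{tangent map} at $x$ is
$$
C(z)\,:=\,\lim_{s\to0+}\,\frac{f(x+sz)-f(x)}{s}\,.
$$
It is linear on the tangent cone of each simplex containing~$x$, and it is
bi-Lipschitz since $f$ is. Thus $C$ is an orientation preserving cone map.

\begin{lemma}\label{l:germ}
If $C\in\cK$, then $f$ is factorable at~$x$.
\end{lemma}

\begin{proof}
Let $\varphi_r$ be a $(1/r)$-Lipschitz function with values in $[0,1]$, equal to
$1$ on the ball $B(0,r)$ and to $0$ outside $B(0,2r)$. Suppose that $d(0)=0$ and
that $d$ is $\tfrac14$-Lipschitz on $B(0,2r)$. Then $\id+\varphi_r d$ is a move
by~\eqref{eq:cut}, so $\id+d$ is factorable at~$0$. By (a), every element of
$\cK$ is therefore factorable at~$0$. Translations are locally factorable, since
$\id+\varphi_r v$ is a move for $r>|v|$. So we can assume that $x=f(x)=0$.

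Since $f$ is $C^1$ on each simplex, the Lipschitz constant of $f-C$ on $B(0,r)$
tends to zero as $r\to0$. The same then holds for
$fC^{-1}-\id=(f-C)\circ C^{-1}$. Hence $fC^{-1}$ is factorable at~$0$, and so
is~$f$.
\end{proof}

\subsection{From germs to maps}

\begin{prop}\label{p:local}
Every locally factorable homeomorphism $f$ of $\rr^n$ with compact support lies
in~$\cF$.
\end{prop}

\begin{proof}
Cover the support $K$ of $f$ by bounded open sets $U_1,\dots,U_m$ such that $f$
agrees on $U_j$ with some $g_j\in\cF$. Choose an open ball $B$ which contains all
$U_j$ and satisfies $g_j\in\cF(B)$ for all~$j$. Put the origin outside
$\overline B$, and take $0<\la<1$ so small that the balls $\la^k\overline B$,
$k\ge0$, are disjoint.

For a homeomorphism $g$ supported in~$B$, let $g^\infty$ be equal to
$\la^k g(\la^{-k}x)$ on $\la^kB$ for each $k\ge0$, and to the identity
elsewhere. The operation $g\mapsto g^\infty$ respects composition and takes
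moves to moves. Thus $g_j^\infty\in\cF$. Put $X:=f^\infty$.

Let $B_0\supset B$ be a ball centered at the origin, and let $e$ be a compactly
supported Lipschitz map with $e(x)=x$ on~$B_0$. For a large integer $N$, put
$\de:=1-\la^{1/N}$ and $\tau:=\id-\de e$. Then $\tau$ is a move, and
$\tau^N(x)=\la x$ on~$B_0$. Therefore $X=f\,\tau^NX\tau^{-N}$, that is,
$$
f\,=\,\bigl(X\tau X^{-1}\bigr)^N\,\tau^{-N}.
$$
It remains to show that $X\tau X^{-1}\in\cF$ when $N$ is large.

Choose Lipschitz functions $\varphi_j$ with compact support in $U_j$, whose sum
is $1$ on~$K$. The maps
$$
e_j(x)\,:=\,\sum_{k\ge0}\varphi_j(\la^{-k}x)\,x
$$
are Lipschitz, since they consist of disjoint rescaled copies of
$\varphi_j(x)\,x$. Put $s_j:=\id-\de(e_1+\ldots+e_j)$ for $0\le j\le m$, and
$s_{m+1}:=\tau$. For large $N$ all $s_j$ are moves. Then
$\sigma_j:=s_{j-1}^{-1}s_j\in\cF$, and $\tau=\sigma_1\cdots\sigma_{m+1}$.

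The conjugate $X\sigma X^{-1}$ depends only on $\sigma$ and on the values of $X$
at the points moved by~$\sigma$. For $j\le m$, the map $\sigma_j$ fixes the zeros
of~$e_j$. So it moves only points of $\bigcup_k\la^kU_j$, where $X=g_j^\infty$.
Hence
$$
X\sigma_jX^{-1}\,=\,g_j^\infty\,\sigma_j\,(g_j^\infty)^{-1}\,\in\,\cF.
$$
On $\bigcup_k\la^kK$ we have $e=e_1+\ldots+e_m$. So $\sigma_{m+1}$ moves only
points fixed by~$X$, and $X\sigma_{m+1}X^{-1}=\sigma_{m+1}\in\cF$. Multiplying
these relations gives $X\tau X^{-1}\in\cF$.
\end{proof}

\section{General case of the small factorization theorem}\label{s:general}

\subsection{Factoring a cone map}
Write points of $\rr^n$ as $(y,t)\in\rr^{n-1}\times\rr$. The anchor is the
origin, and the horizon is the hyperplane $t=1$.

\begin{prop}\label{p:cone}
Let $n\ge2$, and suppose that Theorem~\ref{t:factor} holds in dimension $n-1$.
Then every orientation preserving cone map of $\rr^n$ lies in~$\cK$.
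\end{prop}

The proof is the following construction.

\begin{algH}
\ \emph{Input:} an orientation preserving cone map $C$ of $\rr^n$.
\emph{Output:} a factorization of $C$ into conical moves.
\end{algH}

\step1 \emph{Bring the support in front of the horizon.}
On some full-dimensional cone, $C$ agrees with a matrix $A\in GL_n^+(\rr)$.
Replace $C$ by $A^{-1}C$, and conjugate by a rotation which brings $(0,-1)$ into
the interior of that cone. Now $C$ is the identity on $\{t\le-M|y|_1\}$ for some
$M>0$. Conjugate by the shear $(y,t)\mapsto(y,\,t+(M+1)|y|_1)$. The result is a
cone map, still denoted by $C$, which is the identity outside
$\Gamma:=\{t\ge|y|_1\}$. By (c), these changes do not affect membership
in~$\cK$.

\step2 \emph{Scale along the rays.}
Since $C$ preserves the half-space $t>0$, we can write
$$
C(y,1)\,=\,b(y)\cdot\bigl(h(y),\,1\bigr),\qquad b(y)>0.
$$
The map $h$ is a homeomorphism of $\rr^{n-1}$, and $h(y)=y$ and $b(y)=1$ for
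$|y|_1\ge1$. Both $h$ and its inverse are projective on each of finitely many
convex polyhedra. So $h$ is piecewise smooth, with compact support.

For a compactly supported homeomorphism $u$ of $\rr^{n-1}$, define its
\emph{lift} by $\widehat u(y,t):=(t\,u(y/t),\,t)$ for $t>0$, and
$\widehat u:=\id$ for $t\le0$. Let $\rho(y,t):=b(y/t)$ for $t>0$, and $\rho:=1$
for $t\le0$. This function is Lipschitz on the unit sphere, since it equals $1$
outside~$\Gamma$. By homogeneity,
$$
C\,=\,\widehat h\circ R,\qquad\text{where}\quad R(x):=\rho(x)\,x.
$$
By (d), we have $R\in\cK$.

\step3 \emph{Factor on the horizon.}
By assumption, there is $r>0$ such that $h$ is a composition of $\ve$-moves
$u_1,\dots,u_m$ of $\rr^{n-1}$ supported in $B(0,r)$, where $\ve:=1/(2+2r)$.

\step4 \emph{Lift the moves.}
Let $u=\id+d$ be one of these moves. Then $|d|\le\ve r$, and
$\widehat u-\id=(t\,d(y/t),\,0)$ for $t>0$. The derivative of $t\,d(y/t)$ in $y$
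has norm at most~$\ve$. Its derivative in $t$ is $d(z)-Dd(z)z$, where $z=y/t$,
and has norm at most $2\ve r$. Thus $\widehat u$ is a conical move. Lifting
respects composition, so $C=\widehat u_1\cdots\widehat u_m\,R\in\cK$. \qed

\subsection{Proof of Theorem~\ref{t:factor}}
Use induction on~$n$. The base is~(b). For $n\ge2$, Proposition~\ref{p:cone}
and Lemma~\ref{l:germ} show that
\begin{equation}\label{eq:germs}
\begin{gathered}
\text{every orientation preserving piecewise smooth homeomorphism}\\
\text{between open subsets of $\rr^n$ is locally factorable.}
\end{gathered}
\end{equation}
(This holds for $n=1$ as well, since the tangent maps are then radial.) By
Proposition~\ref{p:local}, we have $f\in\cF$. There is a diffeomorphism
$\psi:\rr^n\to B$ which is the identity on the support of~$f$. By
Lemma~\ref{l:coord}, we get $f=\psi f\psi^{-1}\in\cF(B)$. Now apply~(a). \qed

\subsection{Proof of Corollary~\ref{c:sphere}}
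In oriented smooth charts, the given map $f$ is locally a composition of
orientation preserving piecewise smooth maps and their inverses. By
\eqref{eq:germs}, it is locally factorable in all such charts. Fix $x\in S^n$ and
a stereographic chart containing $x$ and $f(x)$. In this chart, take $g\in\cF$
which agrees with $f$ near~$x$. Then $g^{-1}f$ is locally factorable, and has
compact support in the stereographic chart $S^n\sm\{x\}$. By
Proposition~\ref{p:local}, it lies in the group $\cF$ of that chart. In either
chart, $\ve'$-moves supported in a fixed ball are $(1+\ve)$-bi-Lipschitz in the
round metric once $\ve'$ is small. Now apply~(a). \qed

\section{Proof of the smoothing theorem}\label{s:smooth}

\subsection{Smoothing compositions of moves}
For locally bi-Lipschitz homeomorphisms $\Om\to\De$, write $g_k\Rightarrow f$ if
the following holds on every compact set: $g_k\to f$ uniformly, $Dg_k$ and
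$(Dg_k)^{-1}$ are uniformly bounded, and $Dg_k\to Df$ in measure. This implies
convergence in $W^{1,p}_{\rm loc}$ for all $p<\infty$.

\begin{lemma}\label{l:comp}
Let $\psi_k\to\psi$ be locally bi-Lipschitz homeomorphisms $\Om\to\De$ which
converge locally uniformly, with $(D\psi_k)^{-1}$ uniformly bounded on compact
sets. If $a_k\to a$ locally in measure on $\De$, then
$a_k\circ\psi_k\to a\circ\psi$ locally in measure. Consequently, the convergence
$\Rightarrow$ is preserved by compositions and inverses.
\end{lemma}

\begin{proof}
On a compact set, preimages under $\psi_k$ and $\psi$ of sets of small measure
have uniformly small measure. So we can replace $a_k$ by~$a$, and by Lusin's
theorem we can replace $a$ by a continuous function. The first claim is then
clear. The second follows from the chain rule, since locally uniform convergence
of homeomorphisms $\Om\to\De$ implies the same for their inverses.
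\end{proof}

Call a homeomorphism of $\Om$ \emph{sparse} if there is a locally finite family
of disjoint open sets $U_i\Subset\Om$, such that the map agrees with some
$a_i\in\cF(U_i)$ on each $U_i$ and is the identity elsewhere. The $a_i$ are its
\emph{pieces}.

\begin{lemma}\label{l:sparse}
The conclusion of Theorem~\ref{t:smooth} holds for every finite composition
$f:\Om\to\De$ of $C^\infty$ diffeomorphisms and sparse maps.
\end{lemma}

\begin{proof}
Mollifying $d$ does not increase $\Lip(d)$. So every move supported in $U$ is a
$\Rightarrow$-limit of $C^\infty$ diffeomorphisms supported in~$U$. By (a) and
Lemma~\ref{l:comp}, so is every element of $\cF(U)$.

List the pieces $a_i$ of all sparse factors of~$f$, and choose such sequences
$a_{i,k}\Rightarrow a_i$. For any choice of indices $\mathbf k=(k_i)$, replacing
each $a_i$ by $a_{i,k_i}$ turns $f$ into a diffeomorphism $g_{\mathbf k}$. Cover
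$\Om$ and $\De$ by locally finite families of compact sets $A_l$ and $A_l'$,
$l\ge1$. Let $E_l(\mathbf k)$ be the expression
$\operatorname{dist}(f,g_{\mathbf k})$ with its norms taken over $A_l$
and~$A'_l$.

Each $a_{i,k}$ preserves $U_i$, and for each factor these sets are relatively
compact and form a locally finite family. Hence $E_l$ depends on only finitely
many indices $k_i$, and each $k_i$ affects only finitely many~$E_l$. By
Lemma~\ref{l:comp}, $E_l$ tends to zero when all the indices it depends on tend to
infinity. So we can choose $\mathbf k$ with $E_l(\mathbf k)<2^{-l}\ve$ for
all~$l$.
\end{proof}

\subsection{Isotopies}
A \emph{PL isotopy} of $\Om$ is a family $h_t$ with $h_0=\id$, such that
$(x,t)\mapsto(h_t(x),t)$ is a PL homeomorphism of $\Om\times[0,1]$. The
\emph{track} of a set $K$ is $\bigcup_th_t(K)$. The next lemma is where
Theorem~\ref{t:factor} enters. The rest of its proof is a version of the
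arguments of Hudson and Zeeman \cite{HZ64}.

\begin{lemma}\label{l:isotopy}
If $h_t$ is a PL isotopy of $\Om$, then $h_1$ is a composition of two sparse
maps.
\end{lemma}

\begin{proof}
For a PL function $\psi:\Om\to[0,1]$, put $h_\psi(x):=h_{\psi(x)}(x)$.

\step1 Fix a compact set $K\subset\Om$. If $\psi$ is constant outside $K$ and
$\Lip(\psi)$ is small enough, then $h_\psi$ is a PL homeomorphism. Indeed, the
preimages of a point $z$ correspond to the fixed points of the map
$s\mapsto\psi(h_s^{-1}(z))$ of $[0,1]$. This map is constant if $z$ is not in the
track of~$K$. The track is compact, so for $z$ in the track the map is a
contraction once $\Lip(\psi)$ is small. Thus $h_\psi$ is a continuous bijection.

\step2 Suppose that all $h_t$ are supported in a compact subset $K$ of an open
set $U\subset\Om$. We claim that $h_1\in\cF(U)$. Choose PL functions
$\la_1,\dots,\la_m\ge0$, each with compact support in an open ball contained
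in~$U$, whose sum is at most $1$ and equals $1$ on~$K$. Let $\de=1/N$ be small,
let $t\le1-\de$, and put $\psi_j:=t+\de(\la_1+\ldots+\la_j)$. Then
$h_{\psi_0}=h_t$ and $h_{\psi_m}=h_{t+\de}$. By Step~1, the map
$h_{\psi_{j-1}}^{-1}h_{\psi_j}$ is a PL homeomorphism. It is supported in the
$j$-th ball, so it lies in $\cF(U)$ by Theorem~\ref{t:factor}. The claim follows.

\step3 Let $\Sigma\subset\Om$ be compact, and let $W$ be a neighborhood of its
track. We construct a PL isotopy $a_t$, supported in a compact subset of~$W$,
which agrees with $h_t$ on a fixed neighborhood of~$\Sigma$. Take a PL function
$\varphi:\Om\to[0,1]$ equal to $1$ near $\Sigma$, whose support is compact and has
its track in~$W$. Let $\de=1/N$ be small. Put $a_0:=\id$, and for
$j\de\le t\le(j+1)\de$ put
$$
a_t\,:=\,h_\psi\,h_{j\de}^{-1}\,a_{j\de},\qquad\text{where}\quad
\psi:=j\de+\min\{t-j\de,\,\de\varphi\}.
$$
By Step~1 this is a PL isotopy. By induction on~$j$, it agrees with $h_t$ where
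$\varphi=1$.

\step4 Exhaust $\Om$ by compact sets $K_i\subset\inte K_{i+1}$. Passing to a
subsequence, we can assume that the tracks of the boundaries $\partial K_i$ have
disjoint neighborhoods $W_i\Subset\Om$ forming a locally finite family. Apply
Step~3 in each $W_i$, and let $a_t$ be the product of the resulting isotopies. By
Step~2, the map $a_1$ is sparse. The isotopy $b_t:=a_t^{-1}h_t$ is the identity
near every $\partial K_i$. It therefore restricts to a compactly supported
isotopy of each shell $\inte K_i\sm K_{i-1}$. By Step~2, the map $b_1$ is sparse
too, and $h_1=a_1b_1$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:smooth}}
We need two classical results.

The first is smoothing theory \cite{Mun60,HM74}. Concordance classes of
smoothings of the PL manifold $\Om$ correspond to homotopy classes of maps
$\Om\to PL/O$, and concordant smoothings are isotopic by a piecewise smooth
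isotopy. The space $PL/O$ is $6$-connected. Under our assumptions, $\Om$ is
contractible or is homotopy equivalent to a complex of dimension at most~$6$, so
there is only one class. Apply this to the smoothing pulled back by~$f$. We obtain
a piecewise smooth homeomorphism $(x,t)\mapsto(H_t(x),t)$ from $\Om\times[0,1]$
to $\De\times[0,1]$, such that $H_1=f$ and $H_0$ is a $C^\infty$ diffeomorphism.

The second is Whitehead's approximation theorem \cite[\S9]{Mun66}. For a
suitable subdivision, the linear interpolation of a piecewise smooth map
approximates the map and its derivative to within any given positive continuous
function. In our case the interpolation has the form
$(x,t)\mapsto(G_t(x),t)$, and $G_1=f$.

Exhaust $\De$ by compact sets $K_i\subset\inte K_{i+1}$. Choose a smooth function
$\varphi:\De\to[0,1]$ which is $0$ near $\partial K_i$ for even~$i$, and $1$ near
$\partial K_i$ for odd~$i$. Write $G_tH_t^{-1}=\id+d_t$. Take the approximation so
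close that $d_t$ tends to zero at $\partial\De$, is locally
$\frac1{20}$-Lipschitz, and satisfies $|d_t|\,|\nabla\varphi|\le\frac1{20}$.
Extended by zero, $d_t$ is $\frac1{20}$-Lipschitz on~$\rr^n$. So $\id+d_t$ is a
homeomorphism of~$\De$, and $h_t:=G_0^{-1}G_t$ is a PL isotopy of~$\Om$. We have
$$
f\,=\,(\id+d_0)\circ H_0\circ h_1.
$$

Now write $\id+d_0=v_2v_1$, where
$$
v_1:=\id+\varphi d_0\qquad\text{and}\qquad
v_2:=\id+\bigl((1-\varphi)d_0\bigr)\circ v_1^{-1}.
$$
Both $v_1-\id$ and $v_2-\id$ are $\frac19$-Lipschitz. The first vanishes near
$\partial K_i$ for even~$i$, and the second vanishes near $\partial\,v_1(K_i)$ for
odd~$i$. So $v_1$ and $v_2$ are sparse, and each of their pieces is a single
move. Lemmas~\ref{l:isotopy} and~\ref{l:sparse} finish the proof. \qed

\section{Proof of the bi-Lipschitz approximation theorem}\label{s:BE}

By Theorem~\ref{t:smooth}, it suffices to approximate $f$ by PL homeomorphisms.
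Throughout this section $n\ge5$, and $f$ is $L$-bi-Lipschitz. Write
$I:=[-\frac12,\frac12]^n$. For a cube $Q$, let $sQ$ be the concentric cube $s$
times as large.

\subsection{Preparation: finitely many models}
We use the following two theorems.

\smallskip
\noindent\textbf{(EK)} (Edwards and Kirby \cite[Thm~5.1]{EK71}.) Let
$C\subset U$ and $D\subset V$ be subsets of $\rr^n$, with $C$ compact, $D$ closed,
and $U,V$ open. For every $\ve>0$ there is $\de>0$ with the following property.
If $h:U\to\rr^n$ is an embedding with $|h-\id|\le\de$ and $h=\id$ on $U\cap V$,
then there is a homeomorphism $u$ of $\rr^n$ with compact support in~$U$, such
that $|u-\id|\le\ve$, \ $u=h$ on~$C$, and $u=\id$ on~$D$.

\smallskip
\noindent\textbf{(KS)} (Kirby and Siebenmann \cite[Essays I, IV, V]{KS77}.) Let
$M\subset\rr^n$ be open, and let $Z$ be a closed subpolyhedron of~$M$. Every PL
structure on $M$ which is standard near $Z$ has a class in $H^3(M,Z;\zz/2)$. Two
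structures with the same class are related by a PL isomorphism which is the
identity near~$Z$, and is closer to the identity than any given positive
continuous function.

\begin{lemma}\label{l:finite}
Fix $L$, a closed polyhedron $D\subset\rr^n$ with finitely many cells, and an
open set $V\supset D$. For every $0<\ve<\frac14$ there is $\de>0$ with the
following property.

Let $\cE$ be a family of PL embeddings $\inte4I\to\rr^n$ which agree with each
other on $V\cap\inte 4I$. Suppose that each of them is within $\de$ of an
$L$-bi-Lipschitz map $F$ with $|F(0)|\le\sqrt n$. Then there is a finite subset
$\cE_0\subset\cE$ such that for every $e\in\cE$ there are $e_0\in\cE_0$ and a PL
homeomorphism $w$ of $\rr^n$ with
$$
e\circ w=e_0\ \text{ on }\tfrac32I,\qquad
w=\id\ \text{ on $D$ and outside }3I,\qquad |w-\id|\le\ve.
$$
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli theorem, we can split $\cE$ into finitely many parts and
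assume that all its members are within $2\de$ of a single map~$F$. Fix
$e_1\in\cE$. For small $\de$ and every $e\in\cE$, we have
$e_1(3I)\subset e(\inte4I)$, as one sees by comparing the degrees of $e$ and $F$
on $\frac72I$. So $h_e:=e^{-1}e_1$ is a PL embedding of $\inte3I$. It is the
identity on $V\cap\inte3I$, and $|h_e-\id|\le4L\de$.

For small $\de$, (EK) gives homeomorphisms $u_e$ with compact support in
$\inte3I$, such that $|u_e-\id|\le\ve/3$, \ $u_e=h_e$ on $\frac52I$, and $u_e=\id$
near~$D$. Thus $u_e$ is PL near
$$
Z\,:=\,2I\,\cup\,D\,\cup\,(\rr^n\sm\inte3I).
$$
The PL structure pulled back by $u_e$ has a class in the \emph{finite} group
$H^3(\rr^n,Z;\zz/2)$. Let $\cE_0$ contain one embedding for each class that
occurs.

Suppose that $e$ and $e_0\in\cE_0$ have the same class. By (KS), there is a
homeomorphism $v$, equal to the identity on~$Z$, such that $|v-\id|\le\ve/3$ and
$w:=u_e\,v\,u_{e_0}^{-1}$ is PL. For $x\in\frac32I$, the point $z:=u_{e_0}^{-1}(x)$
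lies in~$2I$. Hence
$$
e(w(x))\,=\,e(h_e(z))\,=\,e_1(z)\,=\,e_0(h_{e_0}(z))\,=\,e_0(x).
$$
The other properties of $w$ are clear.
\end{proof}

\subsection{Blocks, cells and constants}
Take the Whitney decomposition of $\Om$ into dyadic cubes \cite[Ch.~VI]{Ste70}.
Divide each cube into $2^{kn}$ equal \emph{blocks}, and each block into $R^n$
equal \emph{cells}, where $R\ge2^{10}$ is a power of two. For every cell $Q$ we
have $4Q\subset\Om$. Two cells $Q,Q'$ are \emph{neighbors} if $4Q$ meets $4Q'$.
Their sides then differ by a factor of at most~$4$. Color the cells with colors
$1,\dots,N$, where $N=N(n)$, so that distinct neighbors have different colors.

Let $Q$ be a cell with center $x_Q$ and side~$\ell$. Choose $y_Q\in\ell\,\zz^n$
within $\sqrt n\,\ell$ of $f(x_Q)$. For a map $g$ on $\Om$, put
$$
g^Q(x)\,:=\,\bigl(g(x_Q+\ell x)-y_Q\bigr)/\ell.
$$
For neighbors $Q$ and $Q'$, the maps $g^Q$ and $g^{Q'}$ differ by homotheties of
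the source and the target, taken from a finite list which depends only on $n$
and~$L$. Say that $g$ is \emph{$\de$-close} if $|g^Q-f^Q|\le\de$ on $4I$ for every
cell~$Q$.

Put $t_j:=1+2^{-j-1}$. A \emph{configuration of level~$j$} is a pair
$$
D\,=\,\bigcup\,t_jQ',\qquad V\,=\,\bigcup\,\inte(t_{j-1}Q'),
$$
where $Q'$ runs over some set of neighbors of a cell $Q$, and coordinates are
chosen so that $Q=I$. The number of possible configurations is finite, and they
do not depend on $f$, $k$ or~$R$.

Define $\de_N:=1$. Given $\de_j$, put $\ve_j:=\de_j/(8L)$, and choose
$\de_{j-1}\le\de_j/8$ which works in Lemma~\ref{l:finite} for $\ve_j$ and for all
configurations of level~$j$. These constants depend only on $n$ and~$L$. Finally,
let $\theta$ be the reciprocal of an integer which is large in terms of $n$
and~$L$.

\subsection{Proof of Theorem~\ref{t:BE}}

\step1 \emph{Make the map affine on most blocks.}
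Let $0<\eta\le1/R$. Call a block $P$ \emph{good} if there is an $L$-bi-Lipschitz
affine map $A_P$ with
$$
|f-A_P|\le\eta\cdot\operatorname{side}(P)\ \text{ on }P,\qquad
\int_P|Df-DA_P|\le\eta\,|P|.
$$
By Rademacher's theorem and the Lebesgue differentiation theorem, almost every
point lies in a good block for all large~$k$. So for large $k$ we can fix finitely
many good blocks which cover all of $\Om$ except a set of measure at most~$1/R$.

For each of these blocks, let $P'$ be $P$ without its outer layer of cells.
Apply (EK) to $f^{-1}A_P$ on a concentric cube between $P'$ and~$P$. If $\eta$ is
small in terms of $n$, $L$ and~$R$, we obtain a $(\de_0/4)$-close homeomorphism
$\Om\to\De$ which equals $A_P$ near each~$P'$. Let $Z$ be the union of the
disjoint cubes~$P'$. Since $\Om$ is contractible, $H^3(\Om,Z;\zz/2)=0$. By (KS),
there is a $(\de_0/2)$-close \emph{PL} homeomorphism $\Om\to\De$ which equals
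$A_P$ on each~$P'$.

\step2 \emph{Round the affine parts.}
Triangulate the cells of $P'$, of side~$\ell$, by translates of one standard
triangulation. Round the values of $A_P$ at the vertices interior to $P'$ to the
nearest points of $\theta\ell\,\zz^n$, and interpolate linearly. The change is
supported in~$P'$, has size at most $\sqrt n\,\theta\ell$, and has Lipschitz
constant at most $c\,\theta$, where $c=c(n)\ge1$. Since $\theta$ is small, the
result is a $\de_0$-close PL homeomorphism $g_0:\Om\to\De$.

Give the new color $0$ to every cell $Q$ such that $4Q\subset\inte P'$ for one of
our blocks. For these cells, $g_0^Q$ is determined on $t_0I$ by boundedly many
bounded vectors of $\theta\,\zz^n$. So it belongs to a finite list.

\step3 \emph{Replace the map by models, one color at a time.}
We construct PL homeomorphisms $g_1,\dots,g_N:\Om\to\De$ such that:
\begin{enumerate}
\item[(i)] $g_j$ is $\de_j$-close, and agrees with $g_0$ on the cells of
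color~$0$;
\item[(ii)] for all cells $Q$ of color at most~$j$, the restriction of $g_j^Q$ to
$t_jI$ belongs to a finite list which depends only on $n$, $L$ and~$\theta$.
\end{enumerate}
Suppose that $g_{j-1}$ is given, and let $Q$ be a cell of color~$j$. Its neighbors
of smaller colors define a configuration $(D,V)$ of level~$j$. By (ii), there are
only finitely many possibilities for the restriction of $g_{j-1}^Q$ to
$V\cap\inte4I$. For each configuration and each possibility, apply
Lemma~\ref{l:finite} to the family of \emph{all} embeddings with this restriction
that satisfy the closeness assumption of the lemma. The resulting finite sets
$\cE_0$ depend only on $n$, $L$ and~$\theta$.

For the embedding $e=g_{j-1}^Q$, the lemma gives a homeomorphism~$w$. Rescale it
to a homeomorphism $w_Q$ supported in~$3Q$. These supports are disjoint, so we can
put $g_j:=g_{j-1}\circ\prod_Qw_Q$. This does not change the map on $t_jQ'$ for any
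cell $Q'$ of smaller color, and (ii) follows. The new map is
$4(\de_{j-1}+L\ve_j)$-close, and this number is at most~$\de_j$. This gives~(i).

\step4 \emph{Estimate the error.}
Put $g:=g_N$. By (ii), we have $|Dg|,\,|(Dg)^{-1}|\le M$, where $M$ depends only
on $n$, $L$ and~$\theta$. The point is that $M$ does not depend on $R$ or~$k$.

Keep $\theta$ fixed and let $R\to\infty$, choosing $\eta$ and then $k$ as in
Step~1. By (i), we have $g\to f$ uniformly, and hence $g^{-1}\to f^{-1}$
uniformly. The measure of the complement of the cells of color $0$ tends to zero.
On these cells $|Dg-DA_P|\le c\,\theta$. Since $\eta\to0$, the measure of
$$
E\,:=\,\bigl\{|Dg-Df|>2c\,\theta\bigr\}
$$
tends to zero, and so does the measure of $g(E)$. Therefore
$$
\limsup\,\|Dg-Df\|_{L^p(\Om)}\,\le\,2c\,\theta\,|\Om|^{1/p}.
$$
Outside $E$ we have $|(Dg)^{-1}-(Df)^{-1}|\le4cL^2\theta$. By
Lemma~\ref{l:comp}, the bounded functions $(Df)^{-1}\circ g^{-1}$ converge in
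measure to $D(f^{-1})$. Therefore
$$
\limsup\,\|D(g^{-1})-D(f^{-1})\|_{L^q(\De)}\,\le\,4cL^2\theta\,|\De|^{1/q}.
$$
Since $\theta$ can be taken arbitrarily small, there is a PL homeomorphism $g$
with $\operatorname{dist}(f,g)<\ve/2$. It remains to apply
Theorem~\ref{t:smooth} to~$g$. \qed

\section{Final remarks and open problems}\label{s:fin}

\subsection{Topological obstructions}\label{ss:fin-obstr}
The assumption on $\Om$ in Theorem~\ref{t:smooth} was used only to find the
isotopy~$H_t$. So the theorem holds whenever the class of $f$ in $[\Om,PL/O]$
vanishes.

For $n\ge9$ it fails on some domains, for a classical reason. An exotic
$7$-sphere $\Sigma$ embeds in $\rr^9$ with trivial normal bundle \cite{Bri66}.
Tubular neighborhoods give open subsets $\Om\cong S^7\times\rr^{n-7}$ and
$\De\cong\Sigma\times\rr^{n-7}$ of $\rr^n$. Since $\Sigma$ is PL homeomorphic
to~$S^7$, there is a PL homeomorphism $f:\Om\to\De$ for which the pulled back
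smoothing is the nonzero class of $\Sigma$ in $\pi_7(TOP/O)$, see \cite{KS77}. If a
diffeomorphism were uniformly close to~$f$, it would be isotopic to $f$ near the
core sphere by \cite{EK71}, and this class would vanish. One dimension is left
undecided.

\begin{question}
Does Theorem~\ref{t:smooth} hold for all open subsets of $\rr^8$?
\end{question}

\subsection{Factorization of general maps}\label{ss:fin-general}
By Proposition~\ref{p:local}, membership in $\cF$ is a local property. The Horizon
Algorithm applies when the germs are close to cone maps in the Lipschitz norm,
which general bi-Lipschitz germs are not. The first case we cannot handle is that
of maps with cusps.

\begin{question}
Is every compactly supported semialgebraic bi-Lipschitz homeomorphism of $\rr^n$ a
composition of moves?
\end{question}

\subsection{Bounds}
The moves in Theorem~\ref{t:factor} are not PL, since they come from infinite
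repetition. Our proof does not bound their number in terms of $n$, $\ve$ and the
bi-Lipschitz constant of~$f$. Similarly, unlike the planar result in \cite{DP14},
Theorem~\ref{t:BE} gives no bound on the bi-Lipschitz constants of the
approximating maps.

\subsection{The full Ball--Evans problem}
Section~\ref{s:BE} depends on (KS), which is not available in dimension four. It
also depends on the compactness of the family of $L$-bi-Lipschitz maps. We claim
nothing new about PL approximation of general Sobolev homeomorphisms.

\end{document}
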